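\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\ca}[1]{\mathcal{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Abelian varieties with no curves of small gonality]{Abelian varieties over $\QQ(s,t)$ with no curves of small gonality}
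\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every integer $k$ there is an abelian variety over $\QQ(s,t)$ on which every curve, over any extension field, has gonality greater than $k$. In transcendence degree three, we find for each $g\geq 2$ a principally polarized abelian variety of dimension $g$, with endomorphism ring $\ZZ$, on which every curve has gonality greater than $g/5$. The proofs rest on two constraints that a map of small degree to $\PP^1$ imposes on the Kodaira--Spencer maps of all isogeny factors of a Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

An abelian variety $A$ contains no rational curves. Its \emph{gonality} $\gon(A)$, the least gonality of a curve with a non-constant map to $A$ over an algebraic closure of the ground field, measures how far it is from containing one. Over $\CC$ this number can be arbitrarily large. A very general abelian variety of dimension $g$ contains no hyperelliptic curve if $g\geq 3$, by Pirola \cite{Pir89}, and no trigonal curve if $g\geq 4$, by Alzati and Pirola \cite{AP93}. Voisin \cite{Voi18} proved that its gonality tends to infinity with $g$, which answered a question from \cite{BDELU17}, and Martin \cite{Mar20} proved the linear lower bound that she had conjectured.

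These results discard countably many subvarieties of the moduli space, so they guarantee examples only over fields whose transcendence degree grows with the gonality. They do not decide whether the gonality of abelian varieties over a \emph{fixed} field of finite transcendence degree over $\QQ$ is bounded. To our knowledge, the answer was not known for any such field. Over $\Qbar$, it has not even been excluded that every abelian variety has gonality two; for hyperelliptic curves on abelian varieties in positive characteristic, see \cite{OdJ96}.

Our first theorem settles the question for every field of characteristic zero and transcendence degree at least two.

\begin{theorem}\label{theorem:special}
Let $k\geq 1$. Then there is a simple abelian variety $A$ over $\overline{\QQ(s,t)}$ with $\gon(A)>k$. Consequently, there is a non-zero abelian variety over $\QQ(s,t)$ of gonality greater than $k$.
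\end{theorem}

Gonality is unchanged by field extensions. Thus, for any embedding of the ground field in $\CC$, we have $A(L)=A(\CC)$ for all extensions $L/\CC(x)$ of degree at most $k$, and $\Sym^k(A_\CC)$ contains no rational curve.

The abelian varieties that we construct for Theorem \ref{theorem:special} have multiplication by a CM field, and their dimension is enormous compared with $k$. With one more variable we can remove the extra endomorphisms, prescribe the dimension, and obtain a linear bound.

\begin{theorem}\label{theorem:generic}
Let $m$ and $g$ be positive integers with $3\leq m\leq g(g+1)/2$. Then there is a principally polarized abelian variety $A$ of dimension $g$ over $\overline{\QQ(t_1,\dotsc,t_m)}$ such that $\End(A)=\ZZ$ and
\[
\gon(A)>\frac{m-2}{m+2}\cdot g.
\]
In particular, in transcendence degree three one can achieve $\gon(A)>g/5$.
\end{theorem}

Our arguments need at least two independent derivations of the ground field. They say nothing about $\Qbar$ or $\overline{\QQ(t)}$.

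\subsection{Outline of proof}
Each derivation $\partial$ of the ground field gives a Kodaira--Spencer map $\kappa_A(\partial)\colon H^0(A,\Omega_A)\to H^1(A,\OO_A)$. If $A$ is simple and a curve $X$ maps non-trivially to $A$, then these maps form a direct summand of the corresponding maps for $X$. We have no control over the genus of $X$ or over the complementary summand, so we need consequences of small gonality that are independent of both.

Two derivations give a pencil of linear maps, and such a pencil has \emph{minimal indices} in the sense of Kronecker \cite[Chapter XII]{Gan59}. We show that if $X$ has gonality at most $k$, then some integer between $1$ and a constant $N(k)$ is not a minimal index. For this we express the indices through a vector bundle of rank at most $2k$ on $\PP^1\times\PP^1$. The argument there is modelled on Mumford's regularity bound \cite[Lecture 14]{Mum66} and Seidenberg's bound for ascending chains \cite{Sei71}. On the other hand, all of $1,\dotsc,N(k)$ occur as minimal indices at the generic point of a suitable surface in a unitary Shimura variety. This gives Theorem \ref{theorem:special}.

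For Theorem \ref{theorem:generic} we start from a classical fact, cf.\ \cite{CGGH83}: Kodaira--Spencer classes annihilate the quadrics containing the canonical curve, and in particular those containing the scroll swept out by a $g^1_k$. We prove that every isogeny factor of the Jacobian inherits such a scroll, of dimension less than $k$. A dimension count shows that three general symmetric forms in $g$ variables admit no such scroll if $k\leq g/5$.

\section{Notation and conventions}\label{section:conventions}

All fields have characteristic zero, $K$ denotes an algebraically closed field, and $\Qbar\subset\CC$. We put $K_m=\overline{\QQ(t_1,\dotsc,t_m)}$ and write $\partial_i$ for the derivation $\partial/\partial t_i$ of $K_m$. Unless they are described as subvarieties, curves are smooth, projective and connected. A \emph{summand} of a vector bundle on $\PP^1$ is a line bundle that occurs in its splitting into line bundles.

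For a non-zero abelian variety $A$ over $K$, the number $\gon(A)$ is the least $k$ for which there are a curve $X$, a non-constant morphism $X\to A$, and a morphism $X\to\PP^1$ of degree $k$. If such data exist over an algebraically closed extension of $K$, then spreading out and specializing produces them over $K$. Hence the gonality is invariant under such extensions. Note also that $\gon(A\times B)=\min\{\gon(A),\gon(B)\}$.

\section{Kodaira--Spencer maps of abelian varieties over function fields}

This section collects the standard facts on Kodaira--Spencer maps that enter both proofs.

Let $Y$ be a smooth projective variety over $K$ and let $\partial$ be a derivation of $K$. Push out the exact sequence
\[
0\to\Omega_{K/\QQ}\otimes_K\OO_Y\to\Omega_{Y/\QQ}\to\Omega_{Y/K}\to 0
\]
along $\partial\colon\Omega_{K/\QQ}\to K$. The result is an extension of $\Omega_Y=\Omega_{Y/K}$ by $\OO_Y$, with class $\xi_Y(\partial)\in H^1(Y,T_Y)$. Its connecting map
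\[
\kappa_Y(\partial)\colon H^0(Y,\Omega_Y)\to H^1(Y,\OO_Y)
\]
is the cup product with $\xi_Y(\partial)$. By construction, these maps commute with pull-back along morphisms over $K$.

A polarization of an abelian variety $A$ identifies $H^1(A,\OO_A)$ with $\Lie(A)$, which is dual to $H^0(A,\Omega_A)$. In this way $\kappa_A(\partial)$ becomes a bilinear form $\beta_A(\partial)$ on $H^0(A,\Omega_A)$, and this form is symmetric \cite[III.9]{FC90}. For a curve $X$, Serre duality likewise turns $\kappa_X(\partial)$ into the form
\begin{equation}\label{eq:curveform}
\beta_X(\partial)(\omega,\omega')=\langle\xi_X(\partial),\omega\omega'\rangle,\qquad \omega,\omega'\in H^0(X,\Omega_X),
\end{equation}
where $\omega\omega'\in H^0(X,\Omega_X^{\otimes 2})$.

\begin{lemma}\label{lemma:summand}
Let $A$ be a simple abelian variety over $K$, and let $X$ be a curve with a non-constant morphism to $A$. There are decompositions
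\[
H^0(X,\Omega_X)\simeq H^0(A,\Omega_A)\oplus V',\qquad H^1(X,\OO_X)\simeq H^1(A,\OO_A)\oplus Q'
\]
with the following properties.
\begin{enumerate}
\item\label{item:summand} For every $\partial$, the map $\kappa_X(\partial)$ is the direct sum of $\kappa_A(\partial)$ and a map $V'\to Q'$.
\item\label{item:orthogonal} Suppose that $A$ is polarized and $\End(A)=\ZZ$. Then the first decomposition is orthogonal for every $\beta_X(\partial)$, and $\beta_X(\partial)$ restricts to $c\cdot\beta_A(\partial)$ on $H^0(A,\Omega_A)$, with $c\in K^\ast$ independent of $\partial$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $A$ is simple, it is a quotient of the Jacobian $JX$. By Poincar\'e reducibility, there is an isogeny $A\times B\to JX$ under which the canonical polarization pulls back to a product polarization. This isogeny and an Abel--Jacobi map $X\to JX$ induce isomorphisms on $H^0(\Omega)$ and on $H^1(\OO)$. This gives the decompositions, and \eqref{item:summand} follows from functoriality.

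On $JX$, the pairing between $H^0(\Omega)$ and $H^1(\OO)$ defined by the canonical polarization agrees with Serre duality on $X$ up to a non-zero constant. The pairing defined by a polarization is compatible with products and with pull-back along isogenies. If $\End(A)=\ZZ$, then any two polarizations of $A$ are proportional, so \eqref{item:orthogonal} follows.
\end{proof}

We will control endomorphisms by means of the following result.

\begin{theorem}[Masser, Noot]\label{theorem:noot}
Let $\ca X\to S$ be an abelian scheme over a smooth connected variety over $\Qbar$, with geometric generic fiber $\ca X_{\bar\eta}$. Then there is a point $x\in S(\Qbar)$ with $\End(\ca X_x)\otimes\QQ\simeq\End(\ca X_{\bar\eta})\otimes\QQ$.
\end{theorem}

\begin{proof}
See \cite[Corollary 1.5]{Noo95} or \cite{Mas96}.
\end{proof}

For an abelian scheme $f\colon\ca X\to S$ as above and a tangent vector $v\in T_xS$, let $\kappa_x(v)\colon H^0(\ca X_x,\Omega)\to H^1(\ca X_x,\OO)$ be the cup product with the Kodaira--Spencer class of $v$.

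\begin{lemma}\label{lemma:slice}
Let $x\in S(\Qbar)$ and let $v_1,\dotsc,v_m\in T_xS$ be linearly independent. There are a smooth connected locally closed subvariety $Z\subset S$ through $x$, and an identification of $K_m$ with an algebraic closure of $\Qbar(Z)$, such that the geometric generic fiber $A$ of $\ca X|_Z$ has the following properties.
\begin{enumerate}
\item The ring $\End(A)$ embeds in $\End(\ca X_x)$.
\item In any frames of $f_\ast\Omega_{\ca X/S}$ and $R^1f_\ast\OO_{\ca X}$ near $x$, the matrix of $\kappa_A(\partial_i)$ has entries in $\OO_{Z,x}$, and its value at $x$ is the matrix of $\kappa_x(v_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose \'etale coordinates $t_1,\dotsc,t_d$ on a neighbourhood of $x$, vanishing at $x$, such that $\partial/\partial t_i$ has the value $v_i$ at $x$ for $i\leq m$. Let $Z$ be the component through $x$ of the locus $t_{m+1}=\dotsb=t_d=0$. Then $\Qbar(Z)$ is finite over $\Qbar(t_1,\dotsc,t_m)$, and the $\partial_i$ are regular vector fields on $Z$. The first assertion is the injectivity of specialization on endomorphisms. The second holds because the Kodaira--Spencer map of $\ca X|_Z$ along $\partial_i$ is a morphism of vector bundles on $Z$, with geometric generic fiber $\kappa_A(\partial_i)$ and with fiber $\kappa_x(v_i)$ at $x$.
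\end{proof}

\section{Minimal indices for curves of bounded gonality}\label{section:indices}

Here we establish the constraint behind Theorem \ref{theorem:special}: bounded gonality forces a gap among the small minimal indices.

\subsection{Generalities on pencils of linear maps}
Let $\Lambda=\PP^1_K$, with homogeneous coordinates $\lambda_1,\lambda_2$.

\begin{definition}\label{definition:index}
A \emph{pencil} is a pair of linear maps $\kappa_1,\kappa_2\colon V\to Q$ of finite-dimensional vector spaces over $K$. Its \emph{kernel bundle} is
\[
\ca K=\ker\left(\lambda_1\kappa_1+\lambda_2\kappa_2\colon V\otimes\OO_\Lambda\to Q\otimes\OO_\Lambda(1)\right).
\]
An integer $j$ is a \emph{minimal index} of the pencil if $\OO(-j)$ is a summand of $\ca K$.
\end{definition}

These are Kronecker's minimal indices for the columns; for their description by vector bundles, compare \cite{MH78}. They are non-negative, since $\ca K$ is a subsheaf of a trivial bundle. A minimal index of a direct summand of a pencil is a minimal index of the whole pencil.

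We will use the following criterion, which is checked on line bundles: $\OO(-j)$ is a summand of a vector bundle $\ca K$ on $\Lambda$ if and only if
\begin{equation}\label{eq:criterion}
(\lambda_1,\lambda_2)\colon H^0(\ca K(j-1))^{\oplus 2}\to H^0(\ca K(j))\quad\text{is not surjective.}
\end{equation}

\begin{theorem}\label{theorem:gap}
For every $k\geq 1$ there is an integer $N(k)\geq 1$ with the following property. Let $X$ be a curve over $K$ of gonality at most $k$, and let $\xi_1,\xi_2\in H^1(X,T_X)$. Then at least one of the integers $1,\dotsc,N(k)$ is not a minimal index of the pencil $H^0(X,\Omega_X)\to H^1(X,\OO_X)$ given by cup product with $\xi_1$ and $\xi_2$.
\end{theorem}

The point is that $N(k)$ does not depend on the genus of $X$. We deduce the theorem from a statement about vector bundles.

\subsection{Vector bundles on a quadric surface}

\begin{notation}\label{notation:bundle}
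Let $P$ be a second copy of $\PP^1_K$, and let $p\colon P\times\Lambda\to P$ and $q\colon P\times\Lambda\to\Lambda$ be the projections. For a sheaf $\ca F$ on $P\times\Lambda$, write $\ca F(j)=\ca F\otimes q^\ast\OO(j)$, and let $\ca F_x$ be its restriction to $\{x\}\times\Lambda$.

Let $\ca G$ be a vector bundle of rank at most $r$ on $P\times\Lambda$, where $r\geq 1$, such that no $\ca G_x$ with $x\in P(K)$ has a summand of positive degree. Let $L=K(P)$, and let $G$ be the restriction of $\ca G$ to the generic fiber $\Lambda_L$ of $p$. For $j\geq 0$, define $F_j\subset G$ as the image of the evaluation map
\[
H^0(P\times\Lambda,\ca G(j))\otimes_K\OO_{\Lambda_L}(-j)\to G.
\]
\end{notation}

The sheaves $F_j$ are vector bundles on $\Lambda_L$, and $F_j\subset F_{j+1}$. By semicontinuity $H^0(G(-1))=0$, so no summand of $F_j$ has positive degree. As $F_j(j)$ is globally generated, no summand has degree less than $-j$. Thus
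\begin{equation}\label{eq:degree}
-rj\leq\deg(F_j)\leq 0.
\end{equation}

\begin{lemma}\label{lemma:stable}
Let $j\geq 1$ and put $J=(r+1)j+1$. If $F_j=F_J$, then $\OO(-J)$ is not a summand of $q_\ast\ca G$.
\end{lemma}

\begin{proof}
Put $F=F_j$. Let $\ca F\subset\ca G$ be the coherent subsheaf of local sections whose restriction to $\Lambda_L$ lies in $F$. Since $F_i=F$ for $j\leq i\leq J$, we have
\begin{equation}\label{eq:sections}
H^0(\ca F(i))=H^0(\ca G(i))\qquad\text{for } j\leq i\leq J.
\end{equation}
Put $n=J-2$, so that $n-j=rj-1\geq 0$. We claim that
\begin{equation}\label{eq:vanishing}
H^1(P\times\Lambda,\ca F(n))=0.
\end{equation}

We first show that $R^1p_\ast\ca F(n)=0$. The sheaves $\ca F$ and $\ca G/\ca F$ have no $\OO_P$-torsion, so they are flat over $P$. Hence, for every $x\in P(K)$, the map $\ca F_x\to\ca G_x$ is injective and $\ca F_x$ has the same Hilbert polynomial as $F$. So $\ca F_x$ is a vector bundle with no summand of positive degree, and its degree is at least $-rj$ by \eqref{eq:degree}. Each of its summands therefore has degree at least $-rj$. This gives $H^1(\ca F_x(n))=0$ for all $x$, and so $R^1p_\ast\ca F(n)=0$.

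Next we show that $H^1(P,p_\ast\ca F(n))=0$. Let $W=H^0(\ca F(j))$. By \eqref{eq:sections}, there is an exact sequence of vector bundles
\[
0\to R\to W\otimes_K\OO_{\Lambda_L}\to F(j)\to 0.
\]
The bundle $R$ has no summand of positive degree, and $\deg(R)=-\deg(F(j))\geq-rj$. Hence each summand of $R$ has degree at least $-rj$, and $H^1(R(n-j))=0$. It follows that the multiplication map
\[
W\otimes_K H^0(\Lambda,\OO(n-j))\otimes_K L\to H^0(\Lambda_L,F(n))
\]
is surjective. Its target is the generic fiber of the vector bundle $p_\ast\ca F(n)$ on $P$. This bundle is thus generated at the generic point by its global sections. It has no summand of negative degree, so its first cohomology vanishes. The Leray spectral sequence now gives \eqref{eq:vanishing}.

Finally, consider the exact sequence
\[
0\to\ca F(J-2)\to\ca F(J-1)^{\oplus 2}\xrightarrow{(\lambda_1,\lambda_2)}\ca F(J)\to 0.
\]
By \eqref{eq:vanishing}, the map $H^0(\ca F(J-1))^{\oplus 2}\to H^0(\ca F(J))$ is surjective. By \eqref{eq:sections}, the same is true with $\ca G$ in place of $\ca F$. We conclude by applying \eqref{eq:criterion} to the vector bundle $q_\ast\ca G$.
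\end{proof}

\begin{proposition}\label{proposition:bundle}
There is an integer $N$, depending only on $r$, such that for every $\ca G$ as in Notation \ref{notation:bundle}, some $\OO(-j)$ with $2\leq j\leq N$ is not a summand of $q_\ast\ca G$.
\end{proposition}

\begin{proof}
Define two increasing sequences of integers by
\[
j(0)=1,\quad j(i+1)=(r+1)j(i)+1,\qquad i_0=0,\quad i_{a+1}=i_a+r\,j(i_a)+1,
\]
and put $N=j(i_{r+1})$. Suppose that all of $\OO(-2),\dotsc,\OO(-N)$ are summands of $q_\ast\ca G$. By Lemma \ref{lemma:stable}, all inclusions in the chain
\[
F_{j(0)}\subset F_{j(1)}\subset\dotsb\subset F_{j(i_{r+1})}
\]
are strict. A strict inclusion that preserves the rank raises the degree by at least one. By \eqref{eq:degree}, starting from $F_{j(i_a)}$, this can happen at most $r\,j(i_a)$ times in a row. So the rank of $F_{j(i_{a+1})}$ exceeds that of $F_{j(i_a)}$ for $0\leq a\leq r$. Then $F_N\subset G$ has rank at least $r+1$, which is absurd.
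\end{proof}

\subsection{Proof of Theorem \ref{theorem:gap}}

\begin{proof}
Let $\pi\colon X\to P$ be a morphism of degree $d\leq k$, and let $\ca K$ be the kernel bundle of the pencil. The class $\xi_1\otimes\lambda_1+\xi_2\otimes\lambda_2$ in $H^1(X\times\Lambda,T_X\boxtimes\OO(1))$ defines an extension
\[
0\to\OO_X\boxtimes\OO\to\ca E\to\Omega_X\boxtimes\OO(-1)\to 0
\]
on $X\times\Lambda$. Put $\ca G=(\pi\times\mathrm{id})_\ast\ca E$. This is an extension of $\pi_\ast\Omega_X\boxtimes\OO(-1)$ by $\pi_\ast\OO_X\boxtimes\OO$. It is therefore a vector bundle of rank $2d$, and $\ca G_x\simeq\OO^{\oplus d}\oplus\OO(-1)^{\oplus d}$ for every $x\in P(K)$. So $\ca G$ is as in Notation \ref{notation:bundle}, with $r=2k$.

Pushing the extension forward to $\Lambda$ gives an exact sequence
\[
0\to\OO\to q_\ast\ca G\to H^0(X,\Omega_X)\otimes\OO(-1)\to H^1(X,\OO_X)\otimes\OO,
\]
whose last arrow is the cup product with $\lambda_1\xi_1+\lambda_2\xi_2$. Thus $q_\ast\ca G$ is an extension of $\ca K(-1)$ by $\OO$. It splits, because the summands of $\ca K(-1)$ have negative degree. Consequently, if $j$ is a minimal index, then $\OO(-j-1)$ is a summand of $q_\ast\ca G$. We may take $N(k)=N-1$, with $N$ given by Proposition \ref{proposition:bundle} for $r=2k$.
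\end{proof}

\section{Abelian schemes over surfaces in unitary Shimura varieties}

We now prove Theorem \ref{theorem:special} by constructing simple abelian varieties over $K_2$ whose minimal indices have no gap below a given bound. Each index will come from its own archimedean place of a CM field.

\subsection{Pencils with a prescribed index}

\begin{lemma}\label{lemma:open}
Let $j,c\geq 1$. There is a polynomial $D_{j,c}$ over $\QQ$ on the space of pencils $K^{(j+1)c}\to K^{jc}$ such that $j$ is a minimal index of every pencil at which $D_{j,c}\neq 0$. Moreover, $D_{j,c}$ is non-zero at a pencil consisting of two linearly independent matrices over $\QQ$.
\end{lemma}

\begin{proof}
For a pencil with kernel bundle $\ca K$, the space $H^0(\ca K(i))$ is the kernel of
\[
K^{(j+1)c}\otimes H^0(\OO(i))\to K^{jc}\otimes H^0(\OO(i+1)).
\]
For $i=j-1$ both sides have dimension $j(j+1)c$, and we let $D_{j,c}$ be the determinant of this map. For $i=j$ the dimension of the source exceeds that of the target by $c$. So if $D_{j,c}\neq 0$, then $H^0(\ca K(j-1))=0$ and $H^0(\ca K(j))\neq 0$, and $j$ is a minimal index by \eqref{eq:criterion}.

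The kernel bundle of the pencil
\[
(y_0,\dotsc,y_j)\mapsto(\lambda_1y_i-\lambda_2y_{i-1})_{1\leq i\leq j}
\]
is the copy of $\OO(-j)$ generated by $(\lambda_1^j,\lambda_1^{j-1}\lambda_2,\dotsc,\lambda_2^j)$. For the direct sum of $c$ copies of this pencil we get $H^0(\ca K(j-1))=0$, that is, $D_{j,c}\neq 0$. Its two matrices are linearly independent.
\end{proof}

\subsection{Unitary families}
We need the following classical facts.

\begin{theorem}[Shimura]\label{theorem:shimura}
Let $E$ be a CM field with complex embeddings $\sigma_1,\bar\sigma_1,\dotsc,\sigma_N,\bar\sigma_N$. Let $n\geq 3$, and for each $j$ let $a_j,b_j$ be positive integers with $a_j+b_j=n$. There are a smooth connected variety $S$ over $\Qbar$ and an abelian scheme $f\colon\ca X\to S$, with an action of an order in $E$, such that:
\begin{enumerate}
\item\label{item:ranks} The $\sigma_j$-eigenbundles of $f_\ast\Omega_{\ca X/S}$ and $R^1f_\ast\OO_{\ca X}$ have ranks $a_j$ and $b_j$.
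\item\label{item:tangent} For every $x\in S(\Qbar)$, the map $\kappa_x$ induces an isomorphism
\[
T_xS\xrightarrow{\ \sim\ }\bigoplus_{j=1}^N\Hom\left(H^0(\ca X_x,\Omega)_{\sigma_j},H^1(\ca X_x,\OO)_{\sigma_j}\right).
\]
\item\label{item:end} We have $\End(\ca X_{\bar\eta})\otimes\QQ=E$.
\end{enumerate}
\end{theorem}

\begin{proof}
By weak approximation there is a diagonal hermitian form on $E^n$ with signatures $(a_j,b_j)$. Let $S$ be a component of the associated PEL moduli space at sufficiently high level, and let $\ca X$ be the universal family. These are defined over $\Qbar$, see \cite[Section 5]{Kot92}, and \eqref{item:ranks} holds by construction.

The subspaces $H^{1,0}_{\sigma_j}\subset H^1_{\sigma_j}\simeq\CC^n$ identify the universal cover of $S(\CC)$ with an open subset of a product of Grassmannians. The derivative of this period map is the map in \eqref{item:tangent}, which is therefore an isomorphism. Item \eqref{item:end} is \cite[Theorem 5]{Shi63}. For a CM field, the exceptions listed there have $\sum a_jb_j=0$ or $n=2$, and so do not occur here.
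\end{proof}

\subsection{Proof of the theorem in transcendence degree two}

\begin{proof}[Proof of Theorem \ref{theorem:special}]
Let $N=N(k)$ be as in Theorem \ref{theorem:gap}, and let $E$ be a CM field of degree $2N$. Let $n$ be the least common multiple of $3,5,\dotsc,2N+1$. For $1\leq j\leq N$, put
\[
c_j=\frac{n}{2j+1},\qquad a_j=(j+1)c_j,\qquad b_j=jc_j.
\]
Let $\ca X\to S$ be the family provided by Theorem \ref{theorem:shimura}. By Theorem \ref{theorem:noot}, there is a point $x\in S(\Qbar)$ with $\End(\ca X_x)\otimes\QQ\simeq E$. Choose frames of the eigenbundles near $x$. By Lemma \ref{lemma:open} and item \eqref{item:tangent} of Theorem \ref{theorem:shimura}, there are linearly independent $v_1,v_2\in T_xS$ such that, for every $j$, the polynomial $D_{j,c_j}$ is non-zero at the $\sigma_j$-component of the pencil $(\kappa_x(v_1),\kappa_x(v_2))$.

Let $A$ be the abelian variety over $K_2\simeq\overline{\QQ(s,t)}$ that Lemma \ref{lemma:slice} attaches to $x,v_1,v_2$. Its endomorphism ring embeds in a field, so $A$ is simple. The pencil $(\kappa_A(\partial_1),\kappa_A(\partial_2))$ commutes with $E$, so it is the direct sum of its components at the embeddings of $E$. The value of $D_{j,c_j}$ at the $\sigma_j$-component is an element of $\OO_{Z,x}$ that does not vanish at $x$, and hence is non-zero in $K_2$. Therefore all of $1,\dotsc,N$ are minimal indices of $(\kappa_A(\partial_1),\kappa_A(\partial_2))$.

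Let $X$ be any curve over $K_2$ with a non-constant morphism to $A$. By Lemma \ref{lemma:summand}, all of $1,\dotsc,N$ are minimal indices of $(\kappa_X(\partial_1),\kappa_X(\partial_2))$. Theorem \ref{theorem:gap}, applied to $\xi_i=\xi_X(\partial_i)$, shows that $X$ has gonality greater than $k$. Thus $\gon(A)>k$.

For the last assertion, choose a model of $A$ over a finite extension of $\QQ(s,t)$ and take its Weil restriction to $\QQ(s,t)$. Over the algebraic closure, this becomes a product of Galois conjugates of $A$, each of which has the same gonality as $A$.
\end{proof}

\section{Hankel forms on isogeny factors of Jacobians}

This section supplies the second constraint, which is the one used for Theorem \ref{theorem:generic}. It does not depend on Section \ref{section:indices}.

\begin{definition}\label{definition:hankel}
Let $V$ be a vector space of dimension $g$ over $K$, and let $0\leq n\leq g$. A tuple $(\beta_1,\dotsc,\beta_m)$ of symmetric bilinear forms on $V$ is \emph{$n$-Hankel} if there are a vector space $U$ of dimension $g-n$ and linear maps $\phi,\psi\colon U\to V$ such that:
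\begin{enumerate}
\item\label{item:injective} The map $a\phi+b\psi$ is injective for all $(a,b)\in K^2\setminus\{0\}$.
\item\label{item:symmetric} We have $\beta_i(\phi u,\psi u')=\beta_i(\phi u',\psi u)$ for all $i$ and all $u,u'\in U$.
\end{enumerate}
\end{definition}

Condition \eqref{item:injective} says that $\phi$ and $\psi$ are the rows of a $1$-generic matrix of linear forms, whose $2\times 2$ minors define a rational normal scroll of dimension $n$, cf.\ \cite{Eis88}. Condition \eqref{item:symmetric} says that the $\beta_i$ annihilate these minors.

\begin{proposition}\label{proposition:compression}
Let $A$ be a polarized abelian variety over $K_m$ with $\End(A)=\ZZ$. Then the tuple $(\beta_A(\partial_1),\dotsc,\beta_A(\partial_m))$ is $n$-Hankel for some $n<\gon(A)$.
\end{proposition}

\begin{proof}
Put $g=\dim(A)$ and $k=\gon(A)$. Let $X$ be a curve of genus $h$ with a non-constant morphism to $A$ and a morphism $\pi\colon X\to\PP^1$ of degree $k$. Write $H^0(X,\Omega_X)=V\oplus V'$ as in Lemma \ref{lemma:summand}, with $V=H^0(A,\Omega_A)$, and let $\pr$ and $\pr'$ be the two projections. By item \eqref{item:orthogonal} of that lemma, it suffices to treat the restrictions to $V$ of the forms $\beta_i=\beta_X(\partial_i)$.

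Let $W=\pi^\ast H^0(\PP^1,\OO(1))$ and $M=H^0(X,\Omega_X\otimes\pi^\ast\OO(-1))$. Riemann--Roch gives $\dim(M)\geq h-k+1$. For non-zero $w,w'\in W$, consider the map
\[
\Theta_{w,w'}\colon M\to V\oplus V',\qquad u\mapsto\left(\pr(w'u),\,\pr'(wu)\right).
\]
The pairs $([w],[w'])$ for which $\Theta_{w,w'}$ is not injective form a closed subset of $\PP(W)\times\PP(W)$. This subset misses the diagonal, because $\Theta_{w,w}$ is multiplication by $w$. Since the diagonal is an ample curve, the subset is finite. We can therefore fix $w$ such that $\Theta_{w,w'}$ is injective for every $w'\neq 0$.

Complete $w$ to a basis $w,w'$ of $W$, and define
\[
U=\{u\in M\mid wu\in V\},\qquad \phi(u)=wu,\qquad \psi(u)=\pr(w'u).
\]
On $U$, the map $a\phi+b\psi$ agrees with $\Theta_{w,\,aw+bw'}$, which proves condition \eqref{item:injective}. Since $V$ and $V'$ are orthogonal, formula \eqref{eq:curveform} gives
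\[
\beta_i(\phi u,\psi u')=\beta_i(wu,w'u')=\langle\xi_X(\partial_i),\,ww'uu'\rangle.
\]
This is symmetric in $u$ and $u'$, which proves condition \eqref{item:symmetric}. Finally, $\dim(U)\geq\dim(M)-(h-g)\geq g-k+1$, so $n=g-\dim(U)$ is less than $k$.
\end{proof}

\begin{proposition}\label{proposition:count}
Let $m\geq 3$ and $n\geq 0$, and suppose that $n+1\leq\frac{m-2}{m+2}\cdot g$. There is a proper closed subvariety, defined over $\QQ$, of the space of $m$-tuples of symmetric $g\times g$ matrices, which contains every $n$-Hankel tuple over every $K$.
\end{proposition}

The proof uses the well-known linear independence of the minors of a $1$-generic matrix. We include an argument for it.

\begin{lemma}\label{lemma:minors}
Let $\phi,\psi\colon U\to V$ satisfy condition \eqref{item:injective} of Definition \ref{definition:hankel}. Then the map $\bigwedge^2U\to\Sym^2V$ given by $u\wedge u'\mapsto\phi u\cdot\psi u'-\phi u'\cdot\psi u$ is injective.
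\end{lemma}

\begin{proof}
View an element of the kernel as an alternating tensor $\tau\in U\otimes U$. Then $(\phi\otimes\psi)(\tau)$ is alternating as well, which means that $(\phi\otimes\psi)(\tau)=(\psi\otimes\phi)(\tau)$. Let $U_0\subset U$ be the image of $\tau$, regarded as a map $U^\ast\to U$. As $\phi$ and $\psi$ are injective, the two sides of the last equality, regarded as maps $V^\ast\to V$, have images $\phi(U_0)$ and $\psi(U_0)$. So these subspaces coincide. If $U_0\neq 0$, then the endomorphism $\phi^{-1}\psi$ of $U_0$ has an eigenvector, contrary to condition \eqref{item:injective}. Hence $\tau=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:count}]
Let $V=K^g$. Up to isomorphism, a triple $(U,\phi,\psi)$ satisfying condition \eqref{item:injective} is determined by the image of $(\phi,\psi)\colon U\to V\oplus V$. These images form an open subset, defined over $\QQ$, of a Grassmannian of dimension $(g-n)(g+n)$. By Lemma \ref{lemma:minors}, condition \eqref{item:symmetric} imposes $\binom{g-n}{2}$ independent linear conditions on each $\beta_i$. Thus the $n$-Hankel tuples are the image of a variety over $\QQ$ of dimension at most
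\[
(g-n)(g+n)+m\binom{g+1}{2}-m\binom{g-n}{2}.
\]
The hypothesis can be rewritten as $m(g-n-1)\geq 2(g+n)+2$. In particular $n<g$, and the displayed number is less than $m\binom{g+1}{2}$, which is the dimension of the space of all tuples.
\end{proof}

\begin{remark}
Proposition \ref{proposition:count} has no analogue for $m=2$. Indeed, a general pair of symmetric forms is simultaneously diagonalizable, and every tuple of diagonal forms is $1$-Hankel. To see this, identify $K^g$ with the polynomials in $z$ of degree less than $g$ by evaluating at $g$ distinct points. Then take for $U$ the polynomials of degree less than $g-1$, and for $\phi$ and $\psi$ multiplication by $1$ and $z$. This is why we used surfaces with very special tangent planes for Theorem \ref{theorem:special}.
\end{remark}

\section{Abelian schemes over generic subvarieties}

It remains to combine the two propositions of the previous section.

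\begin{proof}[Proof of Theorem \ref{theorem:generic}]
Let $S$ be a component of the moduli space over $\Qbar$ of principally polarized abelian varieties of dimension $g$ with level three structure, and let $f\colon\ca X\to S$ be the universal family. Its geometric generic fiber has endomorphism ring $\ZZ$. By Theorem \ref{theorem:noot}, so does $\ca X_x$ for some $x\in S(\Qbar)$. Choose a frame of $f_\ast\Omega_{\ca X/S}$ near $x$, and give $R^1f_\ast\OO_{\ca X}$ the frame dual to it under the polarization. Then $\kappa_x$ identifies $T_xS$ with the space of symmetric $g\times g$ matrices over $\Qbar$, see \cite[III.9]{FC90}.

Let $H$ be the union of the subvarieties given by Proposition \ref{proposition:count}, taken over the finitely many $n\geq 0$ with $n+1\leq\frac{m-2}{m+2}\cdot g$. Since $m\leq\dim(S)$, we can find linearly independent $v_1,\dotsc,v_m\in T_xS$ such that $(\kappa_x(v_1),\dotsc,\kappa_x(v_m))$ lies outside $H$. Let $A$ be the principally polarized abelian variety over $K_m$ that Lemma \ref{lemma:slice} attaches to these vectors. Then $\End(A)=\ZZ$. Moreover, the tuple $(\beta_A(\partial_1),\dotsc,\beta_A(\partial_m))$ lies outside $H$, because $H$ is closed and its specialization at $x$ lies outside $H$.

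By Proposition \ref{proposition:compression}, this tuple is $n$-Hankel for some $n$ with $n+1\leq\gon(A)$. By the definition of $H$, we must have $n+1>\frac{m-2}{m+2}\cdot g$. This proves the required bound on $\gon(A)$.
\end{proof}

\begin{thebibliography}{BDELU17}

\bibitem[AP93]{AP93}
A.~Alzati and G.~P.~Pirola, \emph{Rational orbits on three-symmetric products of abelian varieties}, Trans. Amer. Math. Soc. \textbf{337} (1993), 965--980.

\bibitem[BDELU17]{BDELU17}
F.~Bastianelli, P.~De~Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[CGGH83]{CGGH83}
J.~Carlson, M.~Green, P.~Griffiths and J.~Harris, \emph{Infinitesimal variations of Hodge structure (I)}, Compos. Math. \textbf{50} (1983), 109--205.

\bibitem[Eis88]{Eis88}
D.~Eisenbud, \emph{Linear sections of determinantal varieties}, Amer. J. Math. \textbf{110} (1988), 541--575.

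\bibitem[FC90]{FC90}
G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Gan59]{Gan59}
F.~R.~Gantmacher, \emph{The theory of matrices}, Vol.~2, Chelsea, 1959.

\bibitem[Kot92]{Kot92}
R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992), 373--444.

\bibitem[MH78]{MH78}
C.~Martin and R.~Hermann, \emph{Applications of algebraic geometry to systems theory: the McMillan degree and Kronecker indices of transfer functions as topological and holomorphic system invariants}, SIAM J. Control Optim. \textbf{16} (1978), 743--755.

\bibitem[Mar20]{Mar20}
O.~Martin, \emph{On a conjecture of Voisin on the gonality of very general abelian varieties}, Adv. Math. \textbf{369} (2020), 107173.

\bibitem[Mas96]{Mas96}
D.~Masser, \emph{Specializations of endomorphism rings of abelian varieties}, Bull. Soc. Math. France \textbf{124} (1996), 457--476.

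\bibitem[Mum66]{Mum66}
D.~Mumford, \emph{Lectures on curves on an algebraic surface}, Ann. of Math. Studies 59, Princeton University Press, 1966.

\bibitem[Noo95]{Noo95}
R.~Noot, \emph{Abelian varieties---Galois representations and properties of ordinary reduction}, Compos. Math. \textbf{97} (1995), 161--171.

\bibitem[OdJ96]{OdJ96}
F.~Oort and J.~de~Jong, \emph{Hyperelliptic curves in abelian varieties}, J. Math. Sci. \textbf{82} (1996), 3211--3219.

\bibitem[Pir89]{Pir89}
G.~P.~Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J. \textbf{59} (1989), 701--708.

\bibitem[Sei71]{Sei71}
A.~Seidenberg, \emph{On the length of a Hilbert ascending chain}, Proc. Amer. Math. Soc. \textbf{29} (1971), 443--450.

\bibitem[Shi63]{Shi63}
G.~Shimura, \emph{On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. (2) \textbf{78} (1963), 149--192.

\bibitem[Voi18]{Voi18}
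C.~Voisin, \emph{Chow ring and gonality of general abelian varieties}, Ann. H. Lebesgue \textbf{1} (2018), 313--332.

\end{thebibliography}

\end{document}
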